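# Optimal convergence rates in the vanishing viscosity limit for hyperbolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $L^1$ convergence rate of the viscous approximations $u_t+A(u)u_x=\varepsilon u_{xx}$ for data of small total variation. If every characteristic field is genuinely nonlinear or linearly degenerate, the error is $O(\sqrt{\varepsilon t})$, with no logarithmic loss. For an arbitrary strictly hyperbolic system, the error at a fixed time is $O(\varepsilon^{1/3})$. Both exponents are optimal.

## 1. Introduction

Let $A(u)$ be a smooth $n\times n$ matrix with real distinct eigenvalues $\lambda_i(u)$ and unit eigenvectors $r_i(u)$, defined near a compact set $\Omega_0\subset\mathbb R^n$. Consider
$$u^\varepsilon_t+A(u^\varepsilon)u^\varepsilon_x=\varepsilon u^\varepsilon_{xx},\qquad u^\varepsilon(0)=\bar u,\qquad \bar u(-\infty)\in\Omega_0. \tag{1}$$
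Bianchini and Bressan [1] proved that, if $\mathrm{TV}(\bar u)$ is small, the solutions are global, depend Lipschitz continuously on $\bar u$ in $L^1$, and converge as $\varepsilon\to0$ to a unique limit $u^0$. When $A=Df$, this limit is the entropy solution of $u_t+f(u)_x=0$.

The $i$-th field is *genuinely nonlinear* if $D\lambda_i\cdot r_i>0$ everywhere, and *linearly degenerate* if $D\lambda_i\cdot r_i\equiv0$.

**Previous results.** For general small BV data, the best bounds on $\|u^\varepsilon(t)-u^0(t)\|_{L^1}$ known to us are:

- $O(\sqrt{\varepsilon t})$ for scalar laws (Kuznetsov [10]);
- $O((1+t)\sqrt\varepsilon\,|\ln\varepsilon|)$ for conservative systems with all fields genuinely nonlinear (Bressan and Yang [5]);
- $O((1+t)\varepsilon^{1/4})$ when linearly degenerate fields are also allowed (Bressan, Huang, Wang and Yang [4]).

We know of no previous rate for general strictly hyperbolic systems. Better rates hold for piecewise smooth solutions with noninteracting shocks [8].

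**Theorem 1.** *There are $\delta_*,C>0$, depending only on $A$ and $\Omega_0$, such that the following holds whenever $\mathrm{TV}(\bar u)\le\delta_*$, $t\ge0$ and $0\le\varepsilon'\le\varepsilon$.*

*(a) If each field is genuinely nonlinear or linearly degenerate, then*
$$\|u^\varepsilon(t)-u^{\varepsilon'}(t)\|_{L^1}\le C\,\mathrm{TV}(\bar u)\,\sqrt t\,\big(\sqrt\varepsilon-\sqrt{\varepsilon'}\big).$$

*(b) With no assumption on the fields,*
$$\|u^\varepsilon(t)-u^{\varepsilon'}(t)\|_{L^1}\le C\,\mathrm{TV}(\bar u)\Big[\sqrt t\,\big(\sqrt\varepsilon-\sqrt{\varepsilon'}\big)+t^{2/3}\big(\varepsilon^{1/3}-\varepsilon'^{1/3}\big)\Big].$$

Conservation form is not required. Part (a) covers the full Euler equations of polytropic gas dynamics, with the viscosity in (1). It is optimal already for the heat equation with step data. The exponent in (b) is also optimal.

**Theorem 2.** *Consider the system*
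$$a_t+a_x=0,\qquad b_t+\big(a(p-b^2)\big)_x=0,\qquad c_t+(b^2-c)_x=0,\qquad p_t+2p_x=0, \tag{2}$$
*which is strictly hyperbolic near the origin. Fix a small $\delta>0$, and consider data with $\|\bar u\|_\infty+\mathrm{TV}(\bar u)\le\delta$.*

*(a) There is $c_\delta>0$ such that, for every small $\varepsilon$, some such datum satisfies $\|u^\varepsilon(1)-u^0(1)\|_{L^1}\ge c_\delta\,\varepsilon^{1/3}$.*

*(b) For every positive function $\varrho(\varepsilon)=o(\varepsilon^{1/3})$, there is a single such datum with*
$$\limsup_{\varepsilon\to0}\ \|u^\varepsilon(1)-u^0(1)\|_{L^1}/\varrho(\varepsilon)=\infty.$$

Thus vanishing viscosity can converge more slowly than the Glimm scheme, whose error is $o(\sqrt\varepsilon\,|\ln\varepsilon|)$ for general strictly hyperbolic conservation laws [11].

**Method.** Our approach resembles an idea of Chen, Pu and Zhang [6]. They compare two models of supersonic flow past an unknown wedge by treating the displacement of the free boundary as an additional unknown. The solutions are compared after this displacement, and the remaining mismatch is inserted in the error formula for a Lipschitz semigroup [2].

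Here the two models are (1) with two infinitesimally close viscosities, and every viscous wave plays the role of a free boundary. For each family we solve a scalar equation for the displacement of its waves. The remaining mismatch is essentially one quadratic term, which we bound by Lyapunov functionals.

We rely on the wave decomposition of [1]. Our two-point functionals adapt its area functional and Kruzhkov's doubling of variables [9]. Infinitesimal shifts of waves appear in [3], and differentiation with respect to viscosity is used for Hamilton–Jacobi equations in [7].

## 2. Preliminaries and reduction

In Sections 2–6, $u$ solves (1) with $\varepsilon=1$, the number $\delta=\mathrm{TV}(\bar u)>0$ is small, and $\lambda_i^*=\lambda_i(\bar u(-\infty))$. Constants in $\lesssim$ and $O(\cdot)$ depend only on $A$ and $\Omega_0$. The linearized operator is
$$\mathcal Lz=z_t+A(u)z_x+(DA(u)z)u_x-z_{xx}.$$
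We use the following results of [1].

**(B1) Stability** (§§2, 10, 11). We have $\|u_x(t)\|_1\lesssim\delta$ for all $t$. Solutions of $\mathcal Lz=0$ satisfy $\|z(t)\|_1\lesssim\|z(s)\|_1$ for $t\ge s\ge0$. There is a time $t_0\ge1$, of order $\delta^{-2}$, such that $\|u_{xx}(t)\|_1\lesssim\delta/\sqrt t$ for $t\le t_0$.

**(B2) Travelling waves** (§4). There are smooth unit vectors $\tilde r_i(u,v,\sigma)$ and smooth scalars $\tilde\lambda_i(u,v,\sigma)$, equal to $r_i(u)$ and $\lambda_i(u)$ when $v=0$, such that
$$(A-\tilde\lambda_i)\tilde r_i=v\big(\tilde r_{i,u}\tilde r_i+(\tilde\lambda_i-\sigma)\tilde r_{i,v}\big).$$
In particular, $\tilde r_{i,\sigma}$, $\tilde r_{i,u\sigma}$, $\tilde r_{i,\sigma\sigma}$ and $\tilde\lambda_{i,\sigma}$ are $O(v)$.

**(B3) Decomposition** (§5). There are a constant $\delta_1>0$ and a smooth odd cutoff $\theta$, with $\theta(s)=s$ for $|s|\le\delta_1$ and $\theta(s)=0$ for $|s|\ge3\delta_1$, such that for $t\ge t_0$
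$$u_x=\sum_iv_i\tilde r_i,\qquad u_t=\sum_i(w_i-\lambda_i^*v_i)\tilde r_i,\qquad \sigma_i=\lambda_i^*-\theta(w_i/v_i).$$
Here $\tilde r_i$ and $\tilde\lambda_i$ are evaluated at $(u,v_i,\sigma_i)$. The components $v_i,w_i$ are $C^{1,1}$ functions of $(u,u_x,u_{xx})$, and hence belong to $W^{2,\infty}$. At each time, $v_i,w_i,v_{i,x},w_{i,x}$ are $O(\delta)$ in $L^1\cap L^\infty$.

Fix $T>t_0$, and write $\iint$ for the integral over $[t_0,T]\times\mathbb R$. We call $f$ **negligible** if $\iint|f|\lesssim\delta$, uniformly in $T$. The symbol $\mathcal N$ denotes any negligible function.

**(B4) Interaction estimates** (§§6–10). Put $P_if=f_t+(\tilde\lambda_if)_x-f_{xx}$. The functions
$$\phi_i=P_iv_i,\qquad \psi_i=P_iw_i,\qquad v_iw_{i,x}-w_iv_{i,x},\qquad G_i=|v_i|\,|(w_i/v_i)_x|^2\,\mathbf 1_{\{|w_i|<3\delta_1|v_i|\}}$$
are negligible. The last two bounds are the area and length estimates. Moreover, for $j\ne i$ and uniformly in $y\in\mathbb R$,
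$$|v_i(t,x)|\,(|v_j|+|w_j|)(t,x+y)\quad\text{is negligible.} \tag{3}$$
The translation is allowed because the transversality lemma of [1, §7] uses only the separation of the ranges of the two drifts and the $L^1$ bounds on data and sources.

On $\{v_i=0\}$ we set $\sigma_i=\lambda_i^*$ and $\sigma_{i,x}=0$. The products $v_i\sigma_{i,x}$ and $v_i\sigma_{i,t}$ are bounded, so $\tilde r_i$ and $\tilde\lambda_i$ are Lipschitz in $(t,x)$. By (B4), both $v_i^2\sigma_{i,x}$ and $v_i\sigma_{i,x}^2$ are negligible.

Theorem 1 reduces to the following estimate.

**Proposition 3.** *Let $\mathcal Lz=u_{xx}$ and $z(0)=0$. Then, for all $T>0$,*
$$\|z(T)\|_1\lesssim\delta\,(T^{1/2}+T^{2/3}).$$
*If each field is genuinely nonlinear or linearly degenerate, then $\|z(T)\|_1\lesssim\delta\,T^{1/2}$.*

*Proof of Theorem 1, given Proposition 3.* By $L^1$ stability we may replace $\bar u$ by a mollification. The solution then depends differentiably on $\varepsilon>0$. Differentiating (1) and rescaling gives
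$$\varepsilon\,\partial_\varepsilon u^\varepsilon(t,x)=z(t/\varepsilon,x/\varepsilon),$$
where $z$ is as in Proposition 3 for the datum $\bar u(\varepsilon\,\cdot)$, which has the same total variation as $\bar u$. Hence $\|\partial_\varepsilon u^\varepsilon(t)\|_1=\|z(t/\varepsilon)\|_1$. Integrating in $\varepsilon$ proves the theorem for $\varepsilon'>0$, and Fatou's lemma gives the case $\varepsilon'=0$. ∎

## 3. The components are almost travelling waves

Fix a family $i$. We drop the index and the tildes, writing $v,w,\sigma,r,\lambda,P$, and so on. Set
$$m=|v|,\qquad V=vr,\qquad \nu=(A-\lambda)r=O(m),$$
$$E=v_x-(\lambda-\sigma)v,\qquad e=v_x-(\lambda-\lambda^*)v-w,\qquad J=r_x-\nu .$$
By (B2), (B3) and the chain rule,
$$E=e+w-\theta v,\qquad J=r_u\sum_{j\ne i}V_j+r_vE+r_\sigma\sigma_x,\qquad V_x=v_xr+v\nu+vJ. \tag{4}$$

On $\{v\neq0\}$, define
$$s=\lambda-\frac{v_x}{v}=\sigma-\frac Ev,\qquad \mathcal M\Theta=\Theta_t+\Big(\lambda-\frac{2v_x}v\Big)\Theta_x-\Theta_{xx}.$$
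The products $v\mathcal M\Theta$ and $m\mathcal M\Theta$ are taken to be zero on $\{v=0\}$. Direct computation gives
$$\begin{gathered}P(v\Theta)=\Theta\phi+v\mathcal M\Theta,\qquad v\mathcal M\Theta=v(\Theta_t+s\Theta_x)-(v\Theta_x)_x,\\ \mathcal M B(\Theta)=B'(\Theta)\mathcal M\Theta-B''(\Theta)\Theta_x^2.\end{gathered} \tag{5}$$

Fix $\delta_2\in(0,\delta_1]$, depending only on $A$ and $\Omega_0$, to be chosen in Lemma 8. We take $\delta\ll\delta_2$.

**Lemma 4.** *The functions $E$, $e$, $w\mathbf 1_{\{|w|>\delta_2m\}}$, $vJ$, $v\mathcal M\sigma$ and $\mathcal LV$ are negligible.*

*Proof.* **Step 1.** Substituting (B3) in $u_{xx}-Au_x-u_t=0$ gives $\sum_j(e_j\tilde r_j+v_jJ_j)=0$. By (4) and (B4),
$$|e|\lesssim\sum_j|v_jJ_j|\lesssim\delta\sum_j|E_j|+\mathcal N. \tag{6}$$

Choose a smooth odd nondecreasing function $h$ with $h=0$ on $[0,\delta_2/2]$, $h=1$ on $[\delta_2,\infty)$, and $h'^2\lesssim|h|$. The function $\Psi=m\,h(w/v)$ is Lipschitz and satisfies $\int\Psi_x\,dx=0$.

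On the support of $h$ we have $m\le2|w|/\delta_2$. Also $|\lambda-\lambda^*|\lesssim\delta$. Young's inequality therefore gives, on $\{v\ne0\}$,
$$\Psi_x=\operatorname{sgn}(v)\,h\,\big(w+(\lambda-\lambda^*)v+e\big)+mh'\,(w/v)_x\ \ge\ \tfrac12|hw|-|e|-CG.$$
Almost everywhere on $\{v=0\}$ we have $\Psi_x=v_x=0$ and $|w|=|e|$. Hence
$$\iint|w|\mathbf 1_{\{|w|>\delta_2m\}}\lesssim\iint(|e|+G).$$
Since $|w-\theta v|\lesssim|w|\mathbf 1_{\{|w|>\delta_2m\}}$, the same bound holds for $\iint|E|$. Sum over the families, insert (6), and absorb the term $\delta\sum_j\iint|E_j|$. This proves the first four assertions.

**Step 2.** By (5), $v\mathcal M(w/v)=\psi-\phi w/v$. Thus
$$v\mathcal M\sigma=-\theta'\,(\psi-\phi w/v)+\theta''\,v\,|(w/v)_x|^2=\mathcal N.$$

**Step 3.** The vector $V$ is $vr_i(u)$ plus $v^2$ times a smooth function of $(u,v,\sigma)$. Hence $V\in W^{2,\infty}$, and $\mathcal LV=0$ almost everywhere on $\{v=0\}$.

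The commutator $(DA\,V)u_x-(DA\,u_x)V$ is negligible by (3). Using $AV=\lambda V+v\nu$ and (5), we obtain on $\{v\ne0\}$
$$\mathcal LV=P(vr)+(v\nu)_x+\mathcal N=v(r_t+sr_x)-(vJ)_x+\mathcal N .$$
Expand by the chain rule, using (4) and $v_t=\phi+(E-\sigma v)_x$. This gives $\mathcal LV=T_1+T_2+T_3+\mathcal N$, where
$$\begin{aligned}
T_1&=r_u\big(v(u_t+\sigma u_x)-Eu_x\big)-\Big(vr_u\sum_{j\ne i}V_j\Big)_x,\\
T_2&=vr_v(v_t+sv_x)-(vr_vE)_x=r_v\big(v\phi-v^2\sigma_x-2Ev_x\big)-vE\,(r_v)_x,\\
T_3&=vr_\sigma(\sigma_t+s\sigma_x)-(vr_\sigma\sigma_x)_x=r_\sigma\,v\mathcal M\sigma-v\sigma_x\,(r_\sigma)_x .
\end{aligned}$$

The $i$-th component of $u_t+\sigma u_x$ is $w-\theta v=\mathcal N$, and the other components are $O(|v_j|+|w_j|)$. Moreover, $(r_u)_x$ is bounded, and $|v_{j,x}|+|V_{j,x}|\lesssim|v_j|+|E_j|$ for every $j$. So $T_1=\mathcal N$ by (3) and Step 1.

Since $v(r_v)_x$ is bounded, $T_2=\mathcal N$. Finally, $|(r_\sigma)_x|\lesssim m+|E|+m|\sigma_x|$ and $v\sigma_x$ is bounded, so $T_3=\mathcal N$. ∎

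## 4. Two weighted identities

For a second point $y$, write $\hat f=f(t,y)$ and $d=y-x$, and set
$$\langle F\rangle=\int_{t_0}^T\!\!\int\!\!\int m\,\hat m\,F\,dx\,dy\,dt.$$
Call $Y(t,x)$ *admissible* if $Y,Y_t,Y_x,Y_{xx}$ are locally in $L^p$ on $\{v\ne0\}$ for all $p<\infty$, and $m\mathcal MY$ and $mY_x^2$ are integrable. By Lemma 4, $\sigma$ is admissible.

**Lemma 5.** *(a) If $\Theta$ is admissible and bounded, then $\big|\iint m\mathcal M\Theta\big|\lesssim\delta\|\Theta\|_\infty$.*

*(b) Let $Y$ be admissible and $D=\hat Y-Y$. Let $\chi=\chi(d)$ and $B=B(D)$ be smooth. Assume that $\chi,\chi',\chi'',B',B''$ are bounded and that $B(D)$ is bounded on the support of $\chi$. Then*
$$\Big\langle\chi B'\,\big(\widehat{\mathcal MY}-\mathcal MY\big)-\chi B''\,(Y_x^2+\hat Y_x^2)-\chi'B'\,(Y_x+\hat Y_x)+\chi'B\,(\hat s-s)\Big\rangle=O\big(\delta^2\|\chi B(D)\|_\infty\big). \tag{7}$$

*Proof.* For $\beta\in C^{1,1}$,
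$$P\beta(v)=\beta'\phi+\lambda_x(\beta-v\beta')-\beta''v_x^2 .$$
First take $\beta=v^2/(2\alpha)$ for $|v|\le\alpha$, and $\beta=|v|-\alpha/2$ otherwise. Then $|\beta-v\beta'|\le\min(m,\alpha)$. Integration and dominated convergence give
$$\alpha^{-1}\iint_{\{m\le\alpha\}}v_x^2\lesssim\delta+o(1)\qquad(\alpha\to0). \tag{8}$$

Next take $\beta=|v|\kappa(|v|/\alpha)$, where $\kappa$ is a smooth cutoff equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. The weight $m_\alpha=\beta(v)$ has compact support in $\{v\neq0\}$, because $v$ is Lipschitz and integrable. By (8), $\iint|Pm_\alpha|\lesssim\delta+o(1)$.

The function $\rho_\alpha=m_\alpha v_x/v-(m_\alpha)_x$ is $O(|v_x|)$ and is supported in $\{\alpha/2\le m\le\alpha\}$. By (8) and Cauchy–Schwarz,
$$\iint|\rho_\alpha f|\to0\quad\text{whenever}\quad\iint mf^2<\infty. \tag{9}$$
To prove (a), integrate the identity
$$P(m_\alpha\Theta)=\Theta\,Pm_\alpha+m_\alpha\mathcal M\Theta+2\rho_\alpha\Theta_x$$
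and let $\alpha\to0$.

For (b), apply the same argument to $m_\alpha\hat m_\alpha\,\chi B$ in the variables $(t,x,y)$. It shows that the bracket $\langle\cdot\rangle$ of
$$\chi B'\big(\widehat{\mathcal MY}-\mathcal MY\big)-\chi B''(Y_x^2+\hat Y_x^2)-2\chi'B'(Y_x+\hat Y_x)-2\chi''B+\chi'B\Big(\hat s-s-\frac{\hat v_x}{\hat v}+\frac{v_x}v\Big)$$
is $O(\delta^2\|\chi B\|_\infty)$. An integration by parts, justified by the same cutoffs and (9), gives
$$\Big\langle\chi'B\Big(\frac{v_x}v-\frac{\hat v_x}{\hat v}\Big)\Big\rangle=\big\langle(\partial_y-\partial_x)(\chi'B)\big\rangle=\big\langle2\chi''B+\chi'B'(Y_x+\hat Y_x)\big\rangle .$$
This proves (7). ∎

## 5. The displacement of the waves

We first smooth the speed. Let $\bar\sigma(t,x)=\int\sigma(t,x+y)k(y)\,dy$, where $k$ is a fixed smooth probability density supported in $(0,1)$.

**Lemma 6.** $\iint m\big((\bar\sigma-\sigma)^2+\bar\sigma_x^2\big)\lesssim\delta$.

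*Proof.* Both squares are $\lesssim\int_0^1|\sigma(x+y)-\sigma(x)|^2dy$. Since $|m_x|\le Cm+|E|$, Gronwall's lemma gives a constant $c>0$ such that
$$m(x+y)\ge c\,m(x)-\int_x^{x+1}|E|\qquad(0\le y\le1).$$
So either $m(x)\le\frac2c\int_x^{x+1}|E|$, or $m\ge\frac c2m(x)>0$ on $[x,x+1]$. In both cases,
$$m(x)\,|\sigma(x+y)-\sigma(x)|^2\lesssim\int_x^{x+1}\big(|E|+m\sigma_x^2\big).$$
Integrate in $y$, $x$ and $t$. ∎

Put $R=v_x-(\lambda-\bar\sigma)v=E+(\bar\sigma-\sigma)v$. Then
$$v\mathcal M\Theta=v\big(\Theta_t+(2\bar\sigma-\lambda)\Theta_x-\Theta_{xx}\big)-2R\,\Theta_x, \tag{10}$$
and Lemmas 4 and 6 give
$$\iint|Rf|\lesssim\delta\|f\|_\infty+\Big(\delta\iint mf^2\Big)^{1/2}. \tag{11}$$

Fix a length $\ell$ with $1\le\ell\le\sqrt T$. We will often use $\ell\le\sqrt T\le T/\ell$ and $\iint m\lesssim\delta T$. Define the **displacement** $\xi$ by
$$\xi_t+(2\bar\sigma-\lambda)\xi_x-\xi_{xx}+g(\xi)=\lambda-\bar\sigma,\qquad \xi(t_0)=0,\qquad g(\xi)=e^{-\ell}\sinh\xi, \tag{12}$$
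and set $q=1+\xi_x$.

To explain (12), note that changing the viscosity dilates an exact travelling wave. This dilation corresponds to $\xi=-(x-\sigma t)$, which solves the equation without $g$ and has $q=0$. The term $g$ keeps the displacement of size $O(\ell)$.

Comparison with constants shows that (12) has a global solution with $|g(\xi)|\lesssim1$, and hence $|\xi|\lesssim\ell$. Also, $0<g'\le|g|+e^{-\ell}$. The coefficients $\lambda$ and $\bar\sigma$ are bounded and uniformly Lipschitz in $x$. Differentiation gives
$$q_t+(2\bar\sigma-\lambda)q_x-q_{xx}=\lambda_xq+\bar\sigma_x(1-2q)-g'\,(q-1). \tag{13}$$
Apply the local parabolic $L^p$ estimates on unit boxes, first to (12) and then to (13). With the Sobolev embedding, they show that $\xi$ and $q$ are admissible and continuous, and that
$$|\xi|+|q|+|q_x|\lesssim\ell. \tag{14}$$

**Lemma 7.** *We have*
$$\iint m(q^2+q_x^2)\lesssim\delta T,\qquad \iint m(|g|+g')\lesssim\frac{\delta T}\ell,\qquad \iint|R|\,(1+|q|+|q_x|)\lesssim\delta\sqrt T. \tag{15}$$
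*Moreover, with $\mathcal I=\iint m^2|q|$,*
$$\iint|\mathcal L(\xi V)-V_x|\lesssim\frac{\delta T}\ell+\mathcal I. \tag{16}$$

*Proof.* By (10) and (12),
$$v\mathcal M\xi=v_x-vg-(2q-1)R. \tag{17}$$
Let $S=\iint m\xi_x^2$. Apply Lemma 5(a) to $\xi^2/2$, and use $\iint\xi m_x=-\iint m\xi_x$. With (11) and (14), this gives
$$S+\iint m\,\xi g\lesssim\delta\ell^2+\iint m|\xi_x|+\ell\iint|R|(1+|\xi_x|)\lesssim\delta T+\sqrt{\delta TS}.$$
Since $\xi g\ge0$, both terms on the left are $O(\delta T)$. The inequality $|g|\le2\xi g/\ell+e^{-\ell/2}$ now yields the second bound in (15).

The right side of (13) is $O(1+|q|)$. Applying Lemma 5(a) to $q^2/2$, we get
$$\iint mq_x^2\lesssim\delta\ell^2+\iint m(1+q^2)+\iint(|E|+m)|q||q_x|\lesssim\delta T+\Big(\delta T\iint mq_x^2\Big)^{1/2}.$$
This completes the first bound in (15). The third follows from (11) and (14).

Finally,
$$\mathcal L(\xi V)=\xi\mathcal LV+(\xi_t-\xi_{xx})V+\xi_x(AV-2V_x).$$
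Inserting $AV=\lambda V+v\nu$, (4) and (17), we obtain
$$\mathcal L(\xi V)-V_x=\xi\,\mathcal LV-gV-(2q-1)(Rr+vJ)-q\,v\nu .$$
Now (16) follows from Lemma 4, (14), (15) and $\nu=O(m)$. ∎

## 6. Estimates for each type of field

### Genuinely nonlinear fields

**Lemma 8.** *If the field is genuinely nonlinear and $\ell=\sqrt T$, then $\mathcal I\lesssim\delta\sqrt T$.*

*Proof.* We have $\lambda_x=\lambda_uu_x+\lambda_vv_x+\lambda_\sigma\sigma_x$ and $\lambda_ur=D\lambda_i\cdot r_i+O(m)$. By Lemma 4,
$$v_x=w+(\lambda-\lambda^*)v+e=O(\delta_2)\,v+\mathcal N.$$
Choosing $\delta_2$ small, we can therefore write
$$\lambda_x=\kappa v+\rho,\qquad 0<c\le\kappa(t,x)\le C,\qquad m\rho=\mathcal N. \tag{18}$$

Write $v=v_+-v_-$. Multiplying $Pv=\phi$ by $v_+$ gives
$$\frac d{dt}\int v_+^2+\int\lambda_xv_+^2\le2\int\phi\,v_+ .$$
By (18), $\iint v_+^3\lesssim\delta$. Cauchy–Schwarz and (15) then give
$$\iint v_+^2|q|\lesssim\delta\sqrt T. \tag{19}$$

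Next apply Lemma 5(a) to $\sqrt{q^2+\eta^2}$. Discard the term containing $q_x^2$, which has a favourable sign, and let $\eta\to0$. By (10) and (13),
$$-\iint m\lambda_x|q|\le C\delta\ell+\iint\Big(m|\bar\sigma_x|(1+2|q|)+mg'+2|R||q_x|\Big)\lesssim\delta\sqrt T,$$
where we used Lemma 6 and (15). By (18) and (14), the left side equals
$$\iint\kappa\,(v_-^2-v_+^2)\,|q|+O(\delta\ell).$$
Together with (19), this proves the lemma. ∎

### Arbitrary fields

For $0<h<1$, let $\chi_h$ be a smooth cutoff with values in $[0,1]$, supported in $[0,2\ell]$, such that:

- on $[0,h]$, $\chi_h(d)=\chi_*(d/h)$, where $\chi_*$ is a fixed function increasing from $0$ to $1$;
- on $[h,\ell]$, $\chi_h=1$;
- on $[\ell,2\ell]$, $|\chi_h'|\lesssim\ell^{-1}$ and $|\chi_h''|\lesssim\ell^{-2}$.

**Lemma 9.** *For any field, if $\ell=T^{1/3}$, then $\mathcal I\lesssim\delta^2T^{2/3}$.*

*Proof.* Put $K=\langle\mathbf 1_{\{|d|\le2\ell\}}|\hat\sigma-\sigma|\rangle$ and $B_\eta(D)=\sqrt{D^2+\eta^2}$.

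**Step 1: $\mathcal I\lesssim\delta^2T/\ell+K$.** Take $Y=x+\xi$. Then $Y_x=q$ and
$$v\mathcal MY=v(\bar\sigma-g)-2Rq.$$
By (14), $|D|\lesssim\ell\min(1,d)$ on the support of $\chi_h$. Use (7) with $\chi_h$ and $B_\eta$, discard the $B_\eta''$ term, and let $\eta\to0$. We obtain
$$\big\langle\chi_h'\operatorname{sgn}(D)(q+\hat q)\big\rangle\le C\delta^2\ell+\big\langle\chi_h\,|\widehat{\mathcal MY}-\mathcal MY|\big\rangle+\big\langle|\chi_h'|\,|D|\,|\hat s-s|\big\rangle. \tag{20}$$

We let $h\to0$ and examine each term.

On the left, the region $0<d<h$ contributes $2\mathcal I$ in the limit, by continuity of $m$ and $q$ and dominated convergence. The region $\ell<d<2\ell$ contributes
$$O\Big(\frac\delta\ell\iint m|q|\Big)=O(\delta^2T/\ell).$$

By Lemma 6 and (15), the first bracket on the right of (20) is at most
$$K+C\delta\iint\big(m|\bar\sigma-\sigma|+m|g|+|Rq|\big)\lesssim K+\delta^2T/\ell .$$

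In the last bracket, $|\chi_h'||D|\lesssim\ell$ on $0<d<h$, so this region contributes nothing in the limit. On $\ell<d<2\ell$ we have $|\chi'_h||D|\lesssim1$. Since $m|s-\sigma|=|E|$, that region contributes $O(K+\delta^2)$. This proves Step 1.

**Step 2: $K\lesssim\delta^2T^{2/3}$.** Now take $Y=\sigma$, so that $D=\hat\sigma-\sigma$, and let $0<\eta\le1$. Put $\Sigma=\sigma_x^2+\hat\sigma_x^2$. Since $m\mathcal M\sigma$ is negligible, (7) with $\chi\equiv1$ and $B=B_\eta$ gives
$$\langle B_\eta''\,\Sigma\rangle\lesssim\delta^2. \tag{21}$$

Apply (7) again, now with $B=B_\eta'$ and with $\chi$ satisfying
$$|\chi|\le3\ell,\qquad 0\le\chi'\le1,\qquad \chi'=1\ \text{ on }[-2\ell,2\ell].$$
We have $|B_\eta'|\le1$, $0<B_\eta''\le1/\eta$ and $|B_\eta'''|\lesssim B_\eta''/\eta$. Using (21) and Cauchy–Schwarz, we get
$$\big\langle\chi'B_\eta'\,(\hat s-s)\big\rangle\lesssim\frac{\delta^2\ell}\eta+\frac\ell\eta\langle B_\eta''\Sigma\rangle+\langle B_\eta''\rangle^{1/2}\langle B_\eta''\Sigma\rangle^{1/2}\lesssim\delta^2\Big(\frac\ell\eta+\sqrt{\frac T\eta}\Big).$$
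Replacing $\hat s-s$ by $D$ costs $O(\delta^2)$. Since $D\,B'_\eta(D)\ge|D|-\eta$, it follows that
$$K\lesssim\delta^2\Big(\eta T+\frac\ell\eta+\sqrt{\frac T\eta}\Big).$$
Take $\eta=T^{-1/3}$. ∎

### Linearly degenerate fields

These fields need no displacement.

**Lemma 10.** *If the field is linearly degenerate, then $\iint|V_x|\lesssim\delta\sqrt T$.*

*Proof.* Let $\ell=\sqrt T$ and $H=\iint|v_x|<\infty$. Since $\|v\|_\infty\le\|v_x\|_1$, we have $\iint m^2\lesssim\delta H$. By (4) and Lemma 4, it suffices to show that $H\lesssim\delta\sqrt T$.

Linear degeneracy gives $\lambda_ur=O(m)$. Hence
$$|\lambda_x|\lesssim m^2+|v_x|+m|\sigma_x|+\sum_{j\ne i}|v_j|. \tag{22}$$
The difference $D=\hat v-v$ satisfies
$$D_t+(\lambda D)_x+(\hat\lambda D)_y-D_{xx}-D_{yy}=\hat\phi-\phi+\lambda_x\hat v-\hat\lambda_xv .$$
Apply Kato's inequality for $|D|$ and test with $\chi_h(d)$. Writing $\iiint$ for the unweighted integral in $(t,x,y)$, we obtain
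$$-2\iiint\chi_h''|D|\le C\delta\ell+\iiint|\chi_h'|\,|\hat\lambda-\lambda|\,|D|+\iiint\chi_h\big(|\lambda_x|\hat m+|\hat\lambda_x|m\big).$$

As $d\to0^+$, we have $\iint|v(t,x+d)-v(t,x)|=Hd+o(d)$. So, as $h\to0$, the region $0<d<h$ contributes $2H$ to the left side and nothing to the right side. The region $\ell<d<2\ell$ contributes $O(\delta T/\ell)$ to the left side. Using $|\hat\lambda-\lambda|\le\int_x^y|\lambda_x|$ and $|D|\le m+\hat m$, we conclude that
$$H\lesssim\delta\sqrt T+\iiint_{\{|d|\le2\ell\}}m\,|\hat\lambda_x| .$$

Now insert (22). Its first two terms contribute $O(\delta H)$. The third contributes $O(\delta^2\sqrt T)$ by Cauchy–Schwarz. The last contributes $O(\delta\ell)$ by (3). Thus $H\lesssim\delta\sqrt T+\delta H$, and the last term can be absorbed. ∎

### Proof of Proposition 3

For $T\le t_0$, Duhamel's formula and (B1) give $\|z(T)\|_1\lesssim\delta\sqrt T$.

For $T>t_0$, set $Z=\sum_i\xi_iV_i$, with the following choices:

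- for a linearly degenerate field, $\xi_i=0$;
- for a genuinely nonlinear field, $\xi_i$ solves (12) with $\ell=\sqrt T$;
- for any other field, $\xi_i$ solves (12) with $\ell=T^{1/3}$.

Then $Z(t_0)=0$ and $\|Z(T)\|_1\lesssim\delta\sqrt T$. Since $u_{xx}=\sum_iV_{i,x}$, Duhamel's formula for $z-Z$ and (B1) give
$$\|z(T)\|_1\lesssim\delta\sqrt T+\sum_i\iint|\mathcal L(\xi_iV_i)-V_{i,x}| .$$
By (16) and Lemmas 8–10, a summand is $O(\delta\sqrt T)$ in the first two cases and $O(\delta T^{2/3})$ in the third. This proves Proposition 3, and with it Theorem 1. ∎

## 7. Proof of Theorem 2

The notation in this section is independent of Sections 2–6. The eigenvalues of (2) are $1$, $-2ab$, $-1$ and $2$. In the example, the inviscid $b$ is a stationary jump. The incoming wave $a$ makes the width of the viscous layer oscillate, and this oscillation radiates a wave in $c$.

Fix smooth nonnegative $1$-periodic functions $\gamma$ and $\zeta$ of mean one, with disjoint supports, both vanishing near the integers. Fix a small $\beta>0$. We use the data
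$$\bar a(x)=\alpha(-x),\qquad \bar b=\beta\operatorname{sgn}x,\qquad \bar c=0,\qquad \bar p=\beta^2,$$
where $\alpha\ge0$ is supported in $[0,1]$ and has Lipschitz constant at most $\beta\|\gamma'\|_\infty$. Their supremum norm and total variation are $O(\beta)$, hence admissible in Theorem 2 if $\beta$ is small. From now on, constants depend only on $\beta,\gamma,\zeta$.

Let $(a,b,c,p)$ be the viscous solution for $0<\varepsilon\le1$ and $0\le t\le1$. Then $p\equiv\beta^2$ and $a\ge0$. The heat kernel formula gives
$$|a_x|\lesssim1,\qquad |a(t,x)-\alpha(t)|\lesssim|x|+\sqrt\varepsilon. \tag{23}$$
With $k=\beta^2-b^2$, the other two equations are
$$b_t+(ak)_x=\varepsilon b_{xx},\qquad c_t-c_x-k_x=\varepsilon c_{xx}.$$
The constants $\pm\beta$ solve the first equation, so $k\ge0$ by comparison. The function $b-\bar b$ has Gaussian decay in $x$, which justifies the integrations by parts below.

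Since $|x||b-\bar b|=x(\bar b-b)$, we have
$$\frac d{dt}\int|x|\,|b-\bar b|\,dx+\int ak\,dx=2\beta\varepsilon. \tag{24}$$
Thus $\int|x||b-\bar b|\lesssim\varepsilon$. Splitting at $|x|=\sqrt\varepsilon$ and using $k\le2\beta|b-\bar b|$, we get
$$\int|b-\bar b|\,dx\lesssim\sqrt\varepsilon,\qquad \int(|x|+\sqrt\varepsilon)\,k\,dx\lesssim\varepsilon. \tag{25}$$
In particular, for fixed data, $k\to0$ in $L^1$ as $\varepsilon\to0$. The $c$-component of $u^0$ is therefore zero, and it suffices to bound $\|c(1)\|_1$ from below.

**Lemma 11.** *Let $I\subset[0,1]$ be an interval of length $\mu$ with endpoints in $\tau\mathbb Z$, where $0<\tau\le\mu^2$. If $\alpha(t)=\beta\tau\gamma(t/\tau)$ on $I$, then*
$$\|c(1)\|_1\ge c_1\,\mu\sqrt{\varepsilon/\tau}-C_1\,\varepsilon/\tau^2,$$
*where $c_1,C_1>0$ depend only on $\beta,\gamma,\zeta$.*

*Proof.* Put $W(t)=\int k\,dx$, and write $\gamma_\tau=\gamma(t/\tau)\mathbf 1_I$ and $\zeta_\tau=\zeta(t/\tau)\mathbf 1_I$. Both $\gamma_\tau$ and $\zeta_\tau$ are smooth.

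**Step 1: the layer is thin while $\alpha$ is active.** By (23)–(25), $\int_0^1\alpha W\,dt\lesssim\varepsilon$. Hence
$$\int\gamma_\tau W\,dt\lesssim\varepsilon/\tau. \tag{26}$$

**Step 2: the layer spreads while $\alpha$ vanishes.** Let $F(b)=\beta^2b-b^3/3$. By (23) and (25),
$$\int ak\,b_x\,dx=2F(\beta)\,a(t,0)-\int a_x\big(F(b)-F(\bar b)\big)dx=\tfrac43\beta^3\alpha(t)+O(\sqrt\varepsilon).$$
Multiplying the equation for $b$ by $2b$ therefore gives
$$2\varepsilon\int b_x^2\,dx=W'+\tfrac83\beta^3\alpha+O(\sqrt\varepsilon).$$
Put $\omega=\int\zeta_\tau W\,dt$. Multiply the last identity by $\zeta_\tau^2$ and integrate in time. Since $\alpha\zeta_\tau=0$, we obtain
$$\varepsilon\int\zeta_\tau^2\int b_x^2\,dx\,dt\lesssim\omega/\tau+\sqrt\varepsilon.$$
On the other hand,
$$W\int b_x^2\,dx\ge\Big(\int\sqrt k\,b_x\,dx\Big)^2=\Big(\frac{\pi\beta^2}2\Big)^2.$$
By Cauchy–Schwarz in time,
$$\varepsilon\mu^2\lesssim\varepsilon\Big(\int\zeta_\tau^{3/2}dt\Big)^2\le\varepsilon\,\omega\int\frac{\zeta_\tau^2}W\,dt\lesssim\frac{\omega^2}\tau+\sqrt\varepsilon\,\omega .$$
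Since $\tau\le\mu^2$, it follows that
$$\omega\gtrsim\min\big(\mu\sqrt{\varepsilon\tau},\ \mu^2\sqrt\varepsilon\big)=\mu\sqrt{\varepsilon\tau}. \tag{27}$$

**Step 3: the radiated wave.** Let $\Phi(s)=\int_{-\infty}^s(\zeta_\tau-\gamma_\tau)\,dt$. This function has compact support and satisfies $|\Phi|\le\tau$ and $|\Phi''|\lesssim1/\tau$. Solve the backward problem
$$\varphi_t-\varphi_x+\varepsilon\varphi_{xx}=0,\qquad\varphi(1,x)=\Phi(1+x).$$
The heat kernel formula gives $|\varphi_x(t,x)-\Phi'(t)|\lesssim(|x|+\sqrt\varepsilon)/\tau$. Testing the equation for $c$ with $\varphi$, and using (25) and (26), we find
$$\tau\|c(1)\|_1\ge-\int c(1)\varphi(1)\,dx=\int_0^1\!\!\int k\,\varphi_x\,dx\,dt\ge\omega-C\varepsilon/\tau .$$
The lemma follows from (27). ∎

Let $\kappa=\min\{1,(c_1/2C_1)^2\}$. Lemma 11 implies that
$$\|c(1)\|_1\gtrsim\mu^{4/3}\varepsilon^{1/3}\qquad\text{whenever}\qquad\tfrac18\kappa\mu^2\tau^3\le\varepsilon\le\kappa\mu^2\tau^3. \tag{28}$$

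For part (a), take $I=[0,1]$ and $\alpha=\beta\tau\gamma_\tau$. Every $\varepsilon\le\kappa$ lies in the range (28) for some $\tau=2^{-j}$ with $j\ge0$.

For part (b), take $I_j=[2^{-j},2^{1-j}]$ and $\mu_j=2^{-j}$ for $j\ge1$. Choose a power of two $\tau_j\le\mu_j^2$ so small that $\varepsilon_j=\kappa\mu_j^2\tau_j^3$ satisfies
$$j\,\varrho(\varepsilon_j)\le\mu_j^{4/3}\varepsilon_j^{1/3}.$$
Define $\alpha(t)=\beta\tau_j\gamma(t/\tau_j)$ on $I_j$, and $\alpha=0$ elsewhere. This single function has Lipschitz constant at most $\beta\|\gamma'\|_\infty$. By (28),
$$\|u^{\varepsilon_j}(1)-u^0(1)\|_1\gtrsim j\,\varrho(\varepsilon_j)\qquad\text{for all }j.$$
This proves Theorem 2. ∎
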